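\documentclass[reqno,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fn}{\mathfrak{n}}
\DeclareMathOperator{\meas}{meas}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Critical sums of three powers in $\mathbb{Z}$}
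\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11P55 (11D45, 11D85, 11N37, 11P05)}

\begin{document}

\begin{abstract}
We show unconditionally that almost every integer can be written as $x^2+y^3+z^6$ with $x,y,z\in\ZZ$. More generally, any indefinite diagonal form with exponents $(2,3,6)$ or $(2,4,4)$ represents almost all of the integers that it represents locally. The main step is an asymptotic formula for a minor arc integral at the square-root barrier.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper is about the integers represented by a diagonal form in three variables. When the reciprocals of the exponents have sum exceeding $1$, a typical integer should have many representations. Thus almost all natural numbers have the shape $x^2+y^3+z^k$, by Davenport and Heilbronn \cite{DH} for $k=3$, Roth \cite{Roth} for $k=4$, and Vaughan \cite{V80} for $k=5$. In the \emph{critical} case, where the sum equals $1$, the number of representations of the natural size is bounded on average. The possible exponents are then $(3,3,3)$, $(2,4,4)$ and $(2,3,6)$. For three cubes, density $1$ results have been obtained under unproved hypotheses by Diaconu \cite{Dia} and Wang \cite{Wang}, and over $\mathbb{F}_q[t]$ by Browning, Glas and Wang \cite{BGW}. We treat the other two cases with no hypothesis.

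Fix non-zero integers $c_1,c_2,c_3$ and let
\[
\Phi(x,y,z)=c_1x^2+c_2y^k+c_3z^l,\qquad (k,l)\in\{(3,6),(4,4)\}.
\]
We assume that $\Phi$ is indefinite, which is automatic if $k=3$. Call $n\in\ZZ$ \emph{admissible} if $\Phi\equiv n \bmod M$ is soluble for every $M\ge1$. For $B\ge2$, put
\[
S_B=\left\{n\in\ZZ: \Phi(x,y,z)=n \text{ has an integer solution with } x^2,|y|^k,z^l\le B|n|\right\}.
\]

\begin{theorem}\label{thm:main}
The admissible integers outside $S_B$ have upper density $O_\Phi((\log B)^{-1/17})$. In particular, the integers $n$ for which $\Phi=n$ fails the integral Hasse principle have density $0$.
\end{theorem}

In the simplest example there are no local obstructions.

\begin{theorem}\label{thm:236}
The integers of the form $x^2+y^3+z^6$, with $x,y,z\in\ZZ$, have density $1$.
\end{theorem}

The closest earlier work on these exponents that we can point to is of two kinds. Hooley's $\Delta$-function \cite{H79} bounds the mean square of the number of representations up to a slowly growing factor; see Robert \cite{Rob}, and de la Bret\`eche and Tenenbaum \cite{BT24}, whose loss is a power of $\log\log X$. Wooley \cite{Woo} showed that the asymptotic formula for two squares, two cubes and two sixth powers fails for $O((\log X)^{3+\eps})$ integers up to $X$. For Theorem~\ref{thm:main} even an upper bound of the right order would not suffice, since we must isolate the diagonal contribution to the mean square. This is done in the following result.

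\begin{theorem}\label{thm:minor}
Let $w\in\cW$ and $\cG(\alpha)$ be as in Definition~\ref{def:weights}, and let $\fn=\fn(K)$ be the minor arcs defined in \eqref{eq:arcs}. For fixed $K\ge 1$, as $X\to\infty$, we have
\[
\int_{\fn}|\cG(\alpha)|^2\dd\alpha=\mu_2^2X\int_{\RR^3}w^2+O_w(XK^{-1/4})+o_{w,K}(X),
\]
where $\mu_2$ is the absolute constant in Lemma~\ref{lem:weights}.
\end{theorem}

The passage from a variance estimate to density $1$, using solutions at many scales, is due to Ghosh and Sarnak \cite{GS} for Markoff surfaces and to Diaconu \cite{Dia} for cubes. We control the local densities through a negative moment, as in \cite[\S\S3--4]{BGW}.

Theorem~\ref{thm:minor} amounts to counting divisors near the square root of the values of a polynomial in four variables. In \S\S\ref{sec:mean}--\ref{sec:quartic} we use small prime factors of $y$ and $z$ to handle moduli just short of the square root. In \S\ref{sec:minor} we move the divisors into this range. The error made is a divisor sum with a kernel of mean zero, which is small by \S\ref{sec:div}. The square is essential to the argument, and we obtain nothing for sums of three cubes.

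\section{Local densities}

Let $X$ be large and put
\[
N=X^{1/2},\quad Y=X^{1/k},\quad P=X^{1/l},\quad L=\log X,\quad L_2=\log\log X,
\]
so that $YP=N$. We fix a small absolute constant $\kappa>0$, as required in \S\ref{sec:minor}, and then an integer $J$ with $J\kappa$ large, as required in \S\S\ref{sec:mean}--\ref{sec:quartic}. Implied constants may depend on $\Phi$, $\kappa$, $J$ and $\eps$. Exponents written as $O(1)$ or $C_i$ never depend on $\kappa$ or $J$. For $S_k(q,a)=\sum_{r\bmod q}e(ar^k/q)$, fixed $c\ne0$ and $(a,q)=1$, we have
\begin{equation}\label{eq:gauss}
S_k(q,ca)\ll q^{1-1/k},\qquad S_k(p,ca)\ll p^{1/2},
\end{equation}
by \cite[Theorem~4.2 and Lemma~4.3]{Vbook}.

\begin{definition}\label{def:weights}
Let $R_j=L^{j\kappa}$, let $\cP_j$ be the set of primes in $(R_j,R_{j+1}]$, and let $\omega_j(y)$ be the number of $p\in\cP_j$ dividing $y$. Put
\[
\varpi(y)=\prod_{1\le j\le J}\omega_j(y),\qquad \varpi^+(y)=\prod_{1\le j\le J}(1+\omega_j(y))\le\tau(y).
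\]
Let $\cW$ be the real span of the smooth products $u_1(x)u_2(y)u_3(z)$ that have compact support in $\mathcal U=\{x,y,z>0: |c_2|y^k>|c_3|z^l\}$. For $w\in\cW$, define
\[
\cG(\alpha)=\sum_{x,y,z\ge1}w\Big(\frac xN,\frac yY,\frac zP\Big)\varpi(y)\varpi(z)e(\alpha\Phi(x,y,z))=\sum_{n\in\ZZ}r_w(n)e(\alpha n).
\]
\end{definition}

\begin{lemma}\label{lem:weights}
Let $X^{1/10}\le Z\le X$ and $b\in\ZZ$.
\begin{enumerate}
\item For fixed $h\ge1$, any prime $p\le R_{J+1}$ and $0\le i\le 4$, the sum of $\varpi^+(y)^h$ over $y\le Z$ with $y\equiv b\bmod p^i$ is $O_h(Z/p^i)$.
\item There are constants $\mu_1,\mu_2>0$ such that, for $h\in\{1,2\}$, fixed $M$ and fixed $u\in C_c^\infty(0,\infty)$,
\[
\sum_{y\equiv b\bmod M}\varpi(y)^hu(y/Z)=\frac{\mu_hZ}{M}\int u+o(Z).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Multiplying out expresses each weight as a non-negative combination of conditions $d\mid y$, where $d=X^{o(1)}$ is a product of boundedly many primes from the $\cP_j$. Now count multiples of $d$, and use $\sum_{p\in\cP_j}1/p\to\rho_j=\log(1+1/j)$. This gives (2) with $\mu_1=\prod\rho_j$ and $\mu_2=\prod(\rho_j+\rho_j^2)$. It also gives (1), since the prime $p$ contributes at most $1$ to a single $\omega_j$.
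\end{proof}

Let $x_t=x_t(y,z)$ be the positive root of $\Phi(x,y,z)=t$, when it exists. The real density
\[
\sigma_\infty(t)=\iint\frac{w(x_t,y,z)}{2|c_1|x_t}\dd y\dd z
\]
is smooth and compactly supported, and satisfies $\int\sigma_\infty(t)e(\gamma t)\dd t=\int w\,e(\gamma\Phi)$.

\begin{proposition}\label{prop:real}
Suppose $c_1>0>c_2$, and let $A\ge1$ be an integer. There exists $w\in\cW$ with $\int w^2\ll A$ and $\sigma_\infty(t)\gg A$ for $|t|\le2$, on whose support $x^2,y^k,z^l\ll2^A$. The implied constants do not depend on $A$.
\end{proposition}

\begin{proof}
For $1\le j\le A$, the rectangle $[\lambda2^{j/k},\lambda2^{(j+1)/k}]\times[2^{j/l},2^{(j+1)/l}]$ has area $\asymp2^{j/2}$. If the constant $\lambda$ is large enough, then $|c_2|y^k\ge2|c_3|z^l+4$ on it, so that $x_t\asymp2^{j/2}$ for $|t|\le2$. Hence the integral of $1/x_t$ over the union of these rectangles is $\asymp A$. The points $(x_t,y,z)$, with $(y,z)$ in the union and $|t|\le2$, therefore form a compact set $\mathcal R\subset\mathcal U$ of volume $\asymp A$. Take a smooth partition of unity by products on a fine grid, and let $w$ be the sum of the members whose support meets $\mathcal R$. Then $0\le w\le1$, with $w=1$ on $\mathcal R$, and $w$ vanishes outside an arbitrarily small neighbourhood of $\mathcal R$.
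\end{proof}

At the finite places we work with
\[
\sigma(M,n)=M^{-2}\#\{(x,y,z)\bmod M:\Phi(x,y,z)\equiv n\bmod M\}.
\]

\begin{proposition}\label{prop:finite}
Uniformly in $M$, we have
\[
\frac1M\sum_{\substack{n\bmod M\\ \sigma(M,n)>0}}\sigma(M,n)^{-1/8}\ll1.
\]
\end{proposition}

\begin{proof}
The left side is multiplicative in $M$, so let $M=p^s$. Suppose first that $p$ is large in terms of $\Phi$. The only singular point of $\Phi$ modulo $p$ is the origin, so Hensel's lemma gives $\sigma(p^s,n)\ge\sigma^*(n)=\sigma(p,n)-p^{-2}\mathbf 1_{p\mid n}$. By orthogonality and \eqref{eq:gauss}, the function $\sigma^*-1$ is $O(p^{-1/2})$, has mean $-p^{-3}$, and has mean square $O(p^{-2})$. Since
\[
1/\sigma^*=1-(\sigma^*-1)+(\sigma^*-1)^2/\sigma^*,
\]
the mean of $1/\sigma^*$ is $1+O(p^{-2})$. By H\"older's inequality, the factor at $p$ is at most $1+O(p^{-2})$.

For the remaining primes, suppose that $\sigma(p^s,n)>0$ and put $v=\min\{s,v_p(12n)\}$. We claim that $\sigma(p^s,n)\ge p^{-4v-2}$. This is trivial if $s\le2v$. Otherwise, Euler's identity shows that at any solution some partial derivative of $\Phi$ has valuation at most $v$. We may vary the other two coordinates freely within their classes modulo $p^{2v+1}$ and solve by Hensel's lemma, which proves the claim. The factor at $p$ is thus $\ll_p\sum_vp^{-v}p^{v/2}\ll1$.
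\end{proof}

\section{Variance analysis for density 1}

In this section we deduce Theorems~\ref{thm:main} and~\ref{thm:236} from Theorem~\ref{thm:minor}, which will be proved in \S\ref{sec:minor}. For a fixed integer $K\ge1$, let $M=K!$ and
\begin{equation}\label{eq:arcs}
\fN=\bigcup_{b\bmod M}\{\alpha\in\RR/\ZZ:\|\alpha-b/M\|\le K/X\},\qquad \fn=(\RR/\ZZ)\setminus\fN.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $c_1>0>c_2$. Indeed, we are free to replace $\Phi$ by $-\Phi$, and then to change the sign of $y$ if $k=3$, or to swap $y$ and $z$ if $k=4$. Let $B$ be large, put $A=\lfloor\log B\rfloor$, and take $w$ from Proposition~\ref{prop:real}. If $X<|n|\le2X$ and $n\notin S_B$, then $r_w(n)=0$.

Write $r_w(n)=r^{\fN}(n)+r^{\fn}(n)$, according to the contributions of the two sets of arcs to $\int\cG(\alpha)e(-\alpha n)\dd\alpha$. Lemma~\ref{lem:weights}(2) gives
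\[
\cG\Big(\frac bM+\frac\gamma X\Big)=\frac{\mu_1^2X}{M^3}\sum_{\mathbf v\bmod M}e\Big(\frac{b\Phi(\mathbf v)}M\Big)\int\sigma_\infty(t)e(\gamma t)\dd t+o(X),
\]
uniformly for $|\gamma|\le K$. Hence, uniformly in $n$,
\[
r^{\fN}(n)=\mu_1^2\sigma(M,n)\sigma_{\infty,K}(n/X)+o(1),
\]
where $\sigma_{\infty,K}$ is the Fourier inversion integral for $\sigma_\infty$, truncated to $|\gamma|\le K$. This tends uniformly to $\sigma_\infty$ as $K\to\infty$. Choose $K$ so large, in terms of $w$, that $\sigma_{\infty,K}(t)\gg A$ for $|t|\le2$ and the error term $O_w(XK^{-1/4})$ in Theorem~\ref{thm:minor} is at most $X$. For large $X$, Parseval's identity then yields
\[
\sum_n|r^{\fn}(n)|^2=\int_{\fn}|\cG|^2\ll AX.
\]

By Proposition~\ref{prop:finite}, all but $O(A^{-1/17}X)$ admissible $n$ with $X<|n|\le2X$ satisfy $\sigma(M,n)\ge A^{-8/17}$. If such an $n$ lies outside $S_B$, then $|r^{\fn}(n)|=|r^{\fN}(n)|\gg A^{9/17}$. This happens for $O(A^{-1/17}X)$ values of $n$. The theorem follows on summing over dyadic ranges.
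\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:236}]
It is enough to find a non-singular solution modulo each prime $p$. For $p=2$ take $(x,y,z)=(n-1,1,0)$, and for $p=3$ take $(1,n-1,0)$. For $p\ge5$, choose $z\in\{0,1\}$ with $p\nmid n-z^6$. The elliptic curve $x^2+y^3=n-z^6$ has at least $p-2\sqrt p>0$ affine points modulo $p$.
\end{proof}

\section{Divisor sums}\label{sec:div}

From now on, implied constants may also depend on any fixed smooth weights. Put
\[
F=c_2(y_1^k-y_2^k)+c_3(z_1^l-z_2^l).
\]
Fix $C\ge1$ and let $X^{9/10}\le X_1\le X$. We write $\sum^\dagger$ for a sum over $1\le y_i\le CX_1^{1/k}$ and $1\le z_i\le CX_1^{1/l}$ with $F\ne0$, in which each term carries the weight $\varpi^+(y_1)\varpi^+(y_2)\varpi^+(z_1)\varpi^+(z_2)$. Recall that Hooley's function is $\Delta(m)=\max_u\#\{d\mid m:u<\log d\le u+1\}$. The first lemma is proved by the method of Erd\H os and Shiu \cite{Shiu}.

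\begin{lemma}\label{lem:sieve}
\begin{enumerate}
\item For fixed $h$ we have $\sum^\dagger\tau(|F|)^h\ll X_1L^{O_h(1)}$. This remains true if the weight is raised to any fixed power.
\item Let $\Gamma,\Gamma_0\ge0$ be arithmetic functions with $\Gamma_0\le\tau^2$. Suppose that $\Gamma(rt)\le\tau(r)^2\Gamma_0(t)$ whenever $t$ is squarefree and coprime to $2c_1r$. Then
\[
\sum\nolimits^\dagger\Gamma(|F|)\ll X_1L^{-1+\eps}\Big(1+\sum_{t\le X}\frac{\mu^2(t)\Gamma_0(t)}t\Big).
\]
\item We have $\sum^\dagger\Delta(|F|)\ll X_1L^\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first prove (1) and (2) without the weights, in which case we may suppose that $X_1=X$. Let $\mathcal X\asymp X$ be the total number of quadruples, and let $\nu(d)$ be the proportion of quadruples modulo $d$ with $d\mid F$. Then $\nu$ is multiplicative and
\[
d\nu(d)=\sum_{q\mid d}q^{-4}\sideset{}{^*}\sum_{a\bmod q}|S_k(q,c_2a)S_l(q,c_3a)|^2.
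\]
By \eqref{eq:gauss}, we have $\nu(d)\ll\tau(d)/d$ and $\nu(p)=1/p+O(1/p^2)$. For $d\le X^{1/10}$, the number of quadruples with $d\mid F$ is $\nu(d)\mathcal X+O(\tau(d)X^{5/6})$. Every $m$ has a divisor $d\le m^{1/20}$ with $\tau(m)\le(2\tau(d))^{O(1)}$, by \cite[Lemma~2.2]{FI}. Part (1) follows.

For (2), fix a small $\delta>0$ and put $Z=X^{1/(\delta L_2)}$. Write $|F|=sm$, where $s$ is composed of primes $p\le Z$ and $m$ of primes $p>Z$. Then $\tau(m)^2\le L^{3\delta}$. If $s>X^{1/100}$, then $F$ has a $Z$-smooth divisor in $(X^{1/100},X^{1/50}]$. By Rankin's trick with exponent $h/\log Z$, the number of such quadruples is $O_h(XL^{2-h\delta/100})$ for every $h$. Since $\Gamma\le\tau^2$, they contribute $O(X/L)$, by (1) and Cauchy's inequality.

Now fix $s\le X^{1/100}$. Selberg's sieve, applied with the primes $p_0<p\le Z$ not dividing $s$ for a large constant $p_0$, shows that this value of $s$ occurs for
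\[
\ll\nu(s)X\frac{s}{\varphi(s)\log Z}+X^{6/7}
\]
quadruples. Write $s=rt$, where $t$ is the product of the primes $p\nmid2c_1$ dividing $s$ exactly once. Then $\Gamma(|F|)\le L^{3\delta}\tau(r)^2\Gamma_0(t)$ and $\nu(s)\ll L^\delta\tau(r)/(rt)$. The integer $r$ is squarefull away from $2c_1$, so $\sum_r\tau(r)^3/r$ converges. Summing over $r$ and $t$ proves (2).

By Lemma~\ref{lem:weights}(1), all moments of the weight are bounded. Thus Cauchy's inequality gives (1) in general. It follows that the quadruples of weight exceeding $L^\eps$ contribute $O(X_1/L)$ to (2), and so (2) also holds in general. For (3), take $\Gamma=\Gamma_0=\Delta$, and use the bound $\sum_{t\le x}\Delta(t)\ll x(\log\log x)^{11/4}$ of Koukoulopoulos and Tao \cite{KT}.
\end{proof}

The next lemma concerns $\Delta_\phi(t;u)=\sum_{d\mid t}\phi(\log d-u)$, where $\phi$ has mean zero. We use the induction on moments of Hall and Tenenbaum \cite{HT}. Divisor sums twisted by a character were treated along similar lines in \cite{BT12}.

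\begin{lemma}\label{lem:flat}
Let $T\ge1$. Let $\phi$ be smooth and supported in $[-T,T]$, with $\int\phi=0$ and $|\phi^{(i)}|\le1$ for $0\le i\le3$. Then
\[
\sum_{t\le X}\frac{\mu^2(t)2^{\omega(t)/2}}{t}\sup_u|\Delta_\phi(t;u)|\ll T^3L^{31/20}.
\]
\end{lemma}

\begin{proof}
Put $V_t(u)=\max_{|v|\le1}|\Delta_\phi(t;u+v)|$. Since $V_t(u)\le V_t(u+v-1)+V_t(u+v+1)$ for $|v|\le1$, we have
\begin{equation}\label{eq:slow}
V_t(u)^j\ll_j\int_{u-2}^{u+2}V_t(v)^j\dd v\qquad(j\ge1).
\end{equation}
Let $h=20$ and $\beta=3/2+1/h$, and let $\mathcal S(y)$ be the set of squarefree $y$-smooth numbers. By \eqref{eq:slow}, it suffices to show that
\[
\Sigma(y)=\sum_{t\in\mathcal S(y)}\frac{2^{\omega(t)/2}}t\|V_t\|_h\ll T^3(\log y)^\beta\qquad(y\ge2).
\]

We begin with the $L^1$ norm. The inequality of Sobolev and Plancherel's theorem give
\[
\|V_t\|_2^2\ll\int(1+\xi^2)|\widehat\phi(\xi)|^2\prod_{p\mid t}|1+p^{i\xi}|^2\dd\xi,
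\]
where $\widehat\phi(\xi)=\int\phi(u)e^{-i\xi u}\dd u\ll T^2\min(|\xi|,|\xi|^{-3})$. Moreover,
\[
\prod_{p\le y}\Big(1+\frac{|1+p^{i\xi}|^2}p\Big)\ll(\log y)^2\Big|\zeta\Big(1+\frac1{\log y}+i\xi\Big)\Big|^2\ll(\log y)^2(|\xi|^{-1}+|\xi|)^2.
\]
Hence $\sum_{t\in\mathcal S(y)}\|V_t\|_2^2/t\ll T^4(\log y)^2$. The function $V_t$ is supported on an interval of length $O(T\log2t)$, and $\sum_{t\in\mathcal S(y)}2^{\omega(t)}(\log2t)/t\ll(\log y)^3$. Two applications of Cauchy's inequality yield
\begin{equation}\label{eq:L1}
\sum_{t\in\mathcal S(y)}\frac{2^{\omega(t)/2}}t\|V_t\|_1\ll T^3(\log y)^{5/2}.
\end{equation}

If $p\nmid t$, then $V_{tp}(u)\le V_t(u)+V_t(u-\log p)$. Thus $\|V_{tp}\|_h\le2^{1/h}\|V_t\|_h+I(t,p)^{1/h}$, where
\[
I(t,p)=\sum_{j=1}^{h-1}\binom hj\int V_t(u)^jV_t(u-\log p)^{h-j}\dd u.
\]
For any $t$ and any $v\ge2$, it follows from \eqref{eq:slow}, Chebyshev's estimate and H\"older's inequality that
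\[
\sum_{\sqrt v<p\le v}\frac{I(t,p)}p\ll\frac1{\log v}\sum_{j=1}^{h-1}\|V_t\|_j^j\|V_t\|_{h-j}^{h-j}\ll\frac{\|V_t\|_1^{h/(h-1)}\|V_t\|_h^{h(h-2)/(h-1)}}{\log v}.
\]
By the inequalities of H\"older and Young, we deduce that
\[
\sum_{\sqrt v<p\le v}\frac{I(t,p)^{1/h}}p\le\frac{\|V_t\|_h}{100}+O\big(\|V_t\|_1(\log v)^{-1+1/h}\big).
\]
Now remove the largest prime factor from each $t>1$ in $\Sigma(y)$. Apply the last bound with $v=y_i=y^{2^{-i}}$, for those $i\ge0$ with $y_i\ge2$, and use \eqref{eq:L1}. This gives
\[
\Sigma(y)\le2^{1/2+1/h}\sum_{p\le y}\frac{\Sigma(p)}p+\frac{\sqrt2}{100}\sum_i\Sigma(y_i)+O(T^3(\log y)^\beta).
\]
Let $\Sigma^*(y)=\sup_{2\le v\le y}\Sigma(v)/(\log v)^\beta$. We have $\sum_{p\le y}(\log p)^\beta/p\sim(\log y)^\beta/\beta$, together with $2^{1/2+1/h}/\beta<0.95$ and $\sqrt2\sum_i2^{-i\beta}<3$. Hence
\[
\Sigma(y)/(\log y)^\beta\le0.99\,\Sigma^*(y)+O(T^3)
\]
once $y$ exceeds an absolute constant. For bounded $y$ we have $\Sigma(y)\ll T$. Therefore $\Sigma^*(y)\ll T^3$.
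\end{proof}

\section{Mean value results}\label{sec:mean}

For $\alpha\in\RR/\ZZ$, define
\[
Q(\alpha)=\min_{q\ge1}\big(q+X\|q\alpha\|\big),\qquad H(\alpha)=X/Q(\alpha),\qquad \fM(Q)=\{\alpha:Q(\alpha)\le Q\}.
\]
Then $\meas\fM(Q)\ll Q^2/X$, and Dirichlet's theorem gives $Q(\alpha)\le2N$, so that $H\gg N$. For a fixed integer $c\ne0$ we have $Q(c\alpha)\asymp Q(\alpha)$. We also note that $\int_E|G(c\alpha)|\dd\alpha\le\int_{cE}|G|$ for any $G$, and that $\meas(cE)\le|c|\meas E$.

\begin{lemma}\label{lem:lattice}
For $C\ge1$ and $T\ge N$, we have
\[
\sum_{1\le d\le CX/T}T(1+T\|d\alpha\|)^{-3}\ll C^2H(\alpha).
\]
\end{lemma}

\begin{proof}
The lattice $\{(d,X(d\alpha-a)):d,a\in\ZZ\}$ has determinant $X$, and its shortest non-zero vector has $\ell^1$ norm $Q(\alpha)$. It therefore has $O(r/Q(\alpha)+r^2/X)$ non-zero vectors of norm at most $r$. For $\lambda\ge1$, take $r=2C\lambda X/T$. We find that $O(C^2\lambda^2H(\alpha)/T)$ of the $d$ satisfy $\|d\alpha\|\le\lambda/T$. Now sum over dyadic $\lambda$.
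\end{proof}

The following is a form of Br\"udern's pruning lemma \cite[Lemma~2]{Bru}.

\begin{lemma}\label{lem:prune}
Let $\Psi(\alpha)=\sum\psi_me(m\alpha)$ be a non-negative trigonometric polynomial, and let $\cQ$ be a set of integers in $[1,Q]$, with $Q\le N$. The integral of $\Psi$ over those $\alpha$ with $\|q\alpha\|\le Q/X$ for some $q\in\cQ$ is
\[
\ll\frac QX\sum_{q\in\cQ}\sum_{|h|\le X/Q}|\psi_{hq}|.
\]
\end{lemma}

\begin{proof}
Put $R=\lfloor X/(2Q)\rfloor$. The function $|R^{-1}\sum_{h=1}^Re(hq\alpha)|^2$ is $\gg1$ when $\|q\alpha\|\le Q/X$, and its Fourier coefficients lie in $[0,1/R]$. Multiply it by $\Psi$, integrate, and sum over $q$.
\end{proof}

By Heath-Brown \cite[Theorems~10 and~11]{HB}, a fixed non-singular surface of degree $d\ge3$ in $\mathbb P^3$ has
\begin{equation}\label{eq:HB}
O(Z^{4/3+16/(9d)+\eps})=O(Z^{52/27+\eps})
\end{equation}
integer points of size at most $Z$ outside its lines. On any line in a diagonal surface, the four terms cancel in pairs. Suppose that $d\in\{3,4,6\}$, $X^{1/10}\le Z\le X$ and $g_y\ll\varpi^+(y)^2$. Then Lemma~\ref{lem:weights}(1) implies that
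\begin{equation}\label{eq:fourth}
\int_0^1\Big|\sum_{y\le Z,\ p^i\mid y}g_ye(\alpha y^d)\Big|^4\dd\alpha\ll(Z/p^i)^2\qquad(p\le R_{J+1},\ i\in\{0,1\}).
\end{equation}

We next show that the fourth moment cannot concentrate on a small set. The argument is a restricted form of Vaughan's efficient differencing \cite{V89}. Chow and Dietmann \cite{CD} have recently used the same fibres of $\alpha\mapsto p^k\alpha$ to study large values of Weyl sums.

\begin{lemma}\label{lem:small}
Let $L^{10^4\kappa}\ll D\le L^{J\kappa}$, and let $i$ be the largest index with $R_{i+1}\le D^{1/33}$. Let
\[
G(\alpha)=\sum_{y\le Z}g_y\omega_i(y)e(\alpha y^k),
\]
where $X^{1/10}\le Z\le X$ and $g_y\ll\varpi^+(y)$. If $\meas E\ll D^{-1/4}$, then $\int_E|G|^4\ll Z^2D^{-1/140}$.
\end{lemma}

\begin{proof}
We have $G=\sum_{p\in\cP_i}G_p$, where $G_p(\alpha)=\sum_{p\mid y}g_ye(\alpha y^k)$. Given $p$, write $G=G'+G''$, where $G'$ contains the terms with $p\nmid y$. By \eqref{eq:fourth} and H\"older's inequality,
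\begin{equation}\label{eq:split}
\int_E|G|^3|G_p|\ll\int_0^1|G''|^3|G_p|+\int_E|G'|^3|G_p|\ll\frac{Z^2}{p^2}+Z\Big(\int_E|G'G_p|^2\Big)^{1/2}.
\end{equation}
The function $G_p$ has period $p^{-k}$. So does the set $E^*=E+p^{-k}\ZZ$, whose measure is at most $p^{-k}$, since $p^{2k}\le D^{8/33}$. Hence
\[
\int_E|G'G_p|^2\le\int_{E^*}\Theta|G_p|^2,\qquad\text{where}\quad\Theta(\alpha)=p^{-k}\sum_{b\bmod p^k}|G'(\alpha+b/p^k)|^2.
\]
The constant term $\Theta_0$ of $\Theta$ is $O(Z)$. The quantity $\|\Theta-\Theta_0\|_2^2$ is at most a weighted count of solutions to
\[
y_1^k-y_2^k=y_3^k-y_4^k\ne0,\qquad y_1^k\equiv y_2^k\bmod p^k,\qquad p\nmid y_1y_2.
\]
Apart from the solutions covered by \eqref{eq:HB}, we have $(y_3,y_4)=(y_1,y_2)$. Given $y_1$, the variable $y_2$ lies in at most $k$ classes modulo $p^k$. Lemma~\ref{lem:weights}(1) now gives $\|\Theta-\Theta_0\|_2^2\ll Z^2/p^k$. Therefore
\[
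\int_{E^*}\Theta|G_p|^2\le\big(\Theta_0(\meas E^*)^{1/2}+\|\Theta-\Theta_0\|_2\big)\|G_p\|_4^2\ll Z^2p^{-1-k/2}.
\]
As $k\ge3$, the left side of \eqref{eq:split} is $O(Z^2p^{-5/4})$. Summing over $p$ gives $\int_E|G|^4\ll Z^2R_i^{-1/4}$. This suffices, because $R_i>D^{1/33}L^{-2\kappa}$.
\end{proof}

For arbitrary fixed $u,\tilde u\in C_c^\infty(0,\infty)$, put
\begin{equation}\label{eq:fg}
f(\alpha)=\sum_y\varpi(y)u(y/Y)e(c_2\alpha y^k),\qquad g(\alpha)=\sum_z\varpi(z)\tilde u(z/P)e(c_3\alpha z^l).
\end{equation}
Then $|fg|^2\ll X$, and $\int|fg|^2\ll N$ by \eqref{eq:fourth}. The following estimate will be established in \S\ref{sec:quartic}.

\begin{proposition}\label{prop:quartic}
Let $k=4$ and $c_2=1$. If $Q\ge X^{1/3}$ and $D=N/Q\gg L^{10^4\kappa}$, then
\[
\int_{\fM(Q)}|f|^4\ll Q(D^{-1/150}+L^{-2}).
\]
\end{proposition}

\begin{proposition}\label{prop:mean}
Let $\theta=10^{-6}$, $K\ge1$ and $L^{10^7\kappa}\le D\le L$. Let $\cB$ be a measurable function with $\cB\ll H$ and $\int_0^1|\cB|\ll N/D$. Then
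\[
\int_{Q(\alpha)>K}|\cB||fg|^2\dd\alpha\ll X(K^{-1/4}+D^{-\theta}).
\]
\end{proposition}

\begin{proof}
Put $D_1=D^{1/1000}$. For $Q\le N/D_1$, let $I(Q)$ be the integral of $|fg|^2$ over $\fM(Q)\setminus\fM(Q/2)$. On this set $\cB\ll X/Q$. Put $Q_0=X^{2/5}$ if $k=3$, and $Q_0=X^{1/3}$ if $k=4$.

Suppose first that $Q\le Q_0$; here we argue much as in \cite[\S4]{Woo}. For $(a,q)=1$ and $|\beta|\le1/2$, it follows from \cite[Theorems~4.1 and~4.2, Lemma~2.8]{Vbook} that
\[
\sum_{v\le V}e\big((a/q+\beta)v^k\big)\ll q^{-1/k}\min(V,|\beta|^{-1/k})+q^{1/2+\eps}(1+V^k|\beta|)^{1/2}.
\]
On our set, $c_2\alpha=a/q+\beta$ with $(a,q)=1$ and $q(1+X|\beta|)\asymp Q$. Expand $\varpi(y)$ as a sum over the factorisations $y=mv$, where $m=p_1\cdots p_J$ with $p_j\in\cP_j$. Applying the last bound to $m^kc_2\alpha$, with partial summation, we obtain
\[
f(\alpha)\ll YQ^{-1/k}\sum_m\frac{(q,m^k)^{1/k}}m+X^\eps Q^{1/2}\ll YQ^{-1/k+\eps},
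\]
since the sum over $m$ is $O((1+\omega(q))^J)$. Next, Lemma~\ref{lem:prune} gives
\[
\int_{\fM(Q)}|g|^2\ll\frac QX\Big(QP+\sum_{\substack{z_1,z_2\ll P\\ z_1\ne z_2}}\varpi(z_1)\varpi(z_2)\tau_Q(z_1,z_2)\Big),
\]
where $\tau_Q$ counts the divisors $q\le Q$ of $c_3(z_1^l-z_2^l)$. We claim that the sum is $O(P^2Q^{1/6+\eps})$. If $Q>X^{1/10}$, this follows from the divisor bound. Otherwise, orthogonality gives
\[
\sum\tau_Q\ll P^2(\log 2Q)\sum_{r\le Q}r^{-3}\sideset{}{^*}\sum_{a\bmod r}|S_l(r,c_3a)|^2\ll P^2Q^{1/6+\eps}.
\]
Here the summand is multiplicative in $r$, and by \eqref{eq:gauss} it is $O(r^{-1/3})$ in general and $O(1/r)$ at primes. The weights are restored by H\"older's inequality, using Lemma~\ref{lem:weights}(1) and $\tau_Q^{1+\eps}\le Q^\eps\tau_Q$. Altogether,
\[
I(Q)\ll Q^{1+\eps}\big(Q^{1-2/k}P^{-1}+Q^{1/6-2/k}\big)\ll Q(X^{-1/40}+Q^{-1/4}).
\]

Suppose next that $Q_0<Q\le N/D_1$. We claim that
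\begin{equation}\label{eq:shell}
I(Q)\ll Q\big((N/Q)^{-1/280}+L^{-2}\big).
\end{equation}
If $k=4$, this follows from Proposition~\ref{prop:quartic} and the bound $|fg|^2\le|f|^4+|g|^4$. If $k=3$, then Lemma~\ref{lem:prune} and \eqref{eq:fourth} give
\[
\int_{\fM(Q)}|g|^4\ll\frac QX(QP^2+P^{4+\eps})\ll\frac{Q^2P^2}X.
\]
We may assume that $J\kappa\ge560$. Then Lemma~\ref{lem:small} gives $\int_{\fM(Q)}|f|^4\ll Y^2\min(N/Q,L^{560})^{-1/140}$, and \eqref{eq:shell} follows by Cauchy's inequality. Summing over dyadic $Q$, we see that the range $K<Q(\alpha)\le N/D_1$ contributes $O(X(K^{-1/4}+D_1^{-1/280}))$.

In the remaining range we have $\cB\ll D_1N$. The set $E$ on which $|\cB|>ND^{-1/2}$ has measure $O(D^{-1/2})$. By Lemma~\ref{lem:small} and \eqref{eq:fourth}, we have $\int_E|fg|^2\ll ND^{-1/280}$. This range therefore contributes $O(XD_1D^{-1/280}+XD^{-1/2})$, which is satisfactory.
\end{proof}

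\section{Fourth powers}\label{sec:quartic}

Our goal here is Proposition~\ref{prop:quartic}. Thus $Y=X^{1/4}$ and $Y^2=QD$. Let $\psi_m$ be the Fourier coefficients of $|f|^4$, so that $\psi_0\ll Y^2$. We shall apply Lemma~\ref{lem:sieve} with $F=y_1^4-y_2^4+z_1^4-z_2^4$.

Let $T=L^{C_1}$, and let $\cQ$ be the set of $q\in(Q/T,Q]$ with $\omega(q)\le L_2^2$. By Lemma~\ref{lem:prune}, the arcs in $\fM(Q)$ with $q\notin\cQ$ contribute
\[
\ll\frac QD+\frac QX\sum|\psi_m|\tau(|m|),
\]
where the sum runs over $m\ne0$ with $|m|\le X/T$ or $\tau(|m|)>2^{L_2^2}$. All four variables have order $Y$, so there are $O(X/T)$ quadruples with $|F|\le X/T$. By Cauchy's inequality and Lemma~\ref{lem:sieve}(1), the sum is $O(X/L^2)$ if $C_1$ is large enough.

It remains to consider the set $\fM'$ of points
\[
\alpha=a/q+\beta,\qquad q\in\cQ,\quad(a,q)=1,\quad q|\beta|\le Q/X.
\]
We attach to each $\alpha\in\fM'$ the least such $q$. For any $j\le J$, writing $\varpi_j=\prod_{i\ne j}\omega_i$, we have
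\begin{equation}\label{eq:bilinear}
f(\alpha)=\sum_{p\in\cP_j}f_p(p^4\alpha),\qquad f_p(\alpha)=\sum_v\varpi_j(v)u(pv/Y)e(\alpha v^4).
\end{equation}
The choice of $j$ depends on the size of $D$. In what follows $C_2$ is the absolute constant produced by Lemma~\ref{lem:largeD}, and we take $J\kappa\ge C_2$.

\begin{lemma}\label{lem:smallD}
If $L^{10^4\kappa}\ll D\le L^{C_2}$, then $\int_{\fM'}|f|^4\ll QD^{-1/150}$.
\end{lemma}

\begin{proof}
Let $E=\{\alpha\in\fM':|f(\alpha)|>D^{1/8}Y^{1/2}\}$. The rest of $\fM'$ contributes $O(D^{1/2}Y^2Q^2/X)=O(QD^{-1/2})$. Lemma~\ref{lem:prune} gives
\[
\int_{\fM'}|f|^2\ll\frac QX(QY+Y^{2+\eps})\ll YD^{-2},
\]
whence $\meas E\ll D^{-9/4}$. Use \eqref{eq:bilinear} with the largest $j$ such that $R_{j+1}\le D^{1/2}/2$. Then $R_j\gg D^{1/2}L^{-2\kappa}$.

We first treat the primes $p\nmid q$. Let $E_p$ be the part of $E$ on which $p\nmid q$. The map $\alpha\mapsto p^4\alpha$ is injective on $E_p$. Indeed, if $p^4(\alpha-\alpha')=b\in\ZZ$, then in an obvious notation
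\[
|bqq'-p^4(aq'-a'q)|\le2p^4Q^2/X<1.
\]
Hence $p^4\mid b$, and so $\alpha=\alpha'$ in $\RR/\ZZ$. The set $p^4E_p$ has measure $O(D^{-1/4})$. Lemma~\ref{lem:small} applies to $f_p$, since its index $i$ is less than $j$. Thus
\[
\int_{E_p}|f_p(p^4\alpha)|^4\dd\alpha=p^{-4}\int_{p^4E_p}|f_p|^4\ll p^{-6}Y^2D^{-1/140}.
\]
By Minkowski's inequality, these primes contribute
\[
\ll R_j^{-2}Y^2D^{-1/140}\ll QL^{4\kappa}D^{-1/140}\ll QD^{-1/150}.
\]

At most $L_2^2$ primes divide $q$. By H\"older's inequality, they contribute at most $L_2^6\sum_p\int_{\fM'}|f_p(p^4\alpha)|^4\dd\alpha$. For $m\ge1$, the number of $q\in\cQ$ dividing $p^4m$ is $O(L_2\Delta(m))$. Lemma~\ref{lem:prune} and Lemma~\ref{lem:sieve}(3) therefore give
\[
\int_{\fM'}|f_p(p^4\alpha)|^4\dd\alpha\ll\frac QX\Big(\frac{QY^2}{p^2}+\frac{XL^\eps}{p^4}\Big).
\]
The total is $O(QL^\eps/R_j)=O(QD^{-1/4})$.
\end{proof}

For larger $D$ we exploit cancellation between different primes. Let $\eta=1/200$ and $t\in\RR$, and let $\cP$ be a set of primes in $(R,2R]$, where $L^{200}\le R\le L^{O(1)}$. For $q\in\cQ$, consider the operator
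\[
\cT\phi(a)=\sum_{p\in\cP,\ p\nmid q}p^{it}\phi(p^4a)
\]
on functions on $(\ZZ/q\ZZ)^*$. Norms are taken with respect to the uniform probability measure. Each Dirichlet character $\chi$ is an eigenfunction, with eigenvalue $\sum_pp^{it}\chi^4(p)$. Let $\mathcal N(q)-1$ be the number of $\chi$ whose eigenvalue has modulus exceeding $2R^{1-\eta}$. We count these by means of high moments, as in the work of Matom\"aki and Radziwi\l\l\ \cite{MR} on Dirichlet polynomials.

\begin{lemma}\label{lem:mix}
We have $\mathcal N(q)\ll X^{1/49}$ and $\sum_{q\in\cQ}\mathcal N(q)^2\ll QR$. Furthermore,
\[
\|\cT\phi\|_4\ll R^{1-\eta/2}\|\phi\|_4+R^{1+\eta}\mathcal N(q)^{1/2}\|\phi\|_2.
\]
\end{lemma}

\begin{proof}
Call a primitive character $\psi$ \emph{bad} if $|\sum_{p\in\cP}p^{it}\psi(p)|>R^{1-\eta}$. Given $1\le r\le Q$, let $h$ be the least positive integer with $R^h\ge r^2$, so that $h\le L$. The $h$th power of this character sum has length at most $(2R)^h$, and the squared moduli of its coefficients sum to at most $h!R^h$. By the large sieve, the number of bad $\psi$ of conductor at most $r$ is
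\[
\ll(2h)^hR^{2\eta h}\le R^{4\eta h}\le(r^2R)^{1/50}.
\]
Let $\mathcal N_0(q)$ be the number of bad $\psi$ with conductor dividing $q$. Ordering quadruples of bad characters by their largest conductor, we obtain
\[
\sum_{q\le Q}\mathcal N_0(q)^4\ll Q\sum_{r=1,2,4,\dots}\frac{(r^2R)^{2/25}}r\ll QR^{2/25}.
\]
If $\chi$ has a large eigenvalue, then $\chi^4$ is induced by a bad character, because $\omega(q)\le R^{1-\eta}$. Hence $\mathcal N(q)\ll1+4^{\omega(q)}\mathcal N_0(q)$, which gives the first claim. The second follows by Cauchy's inequality, since $\sum_{q\le Q}256^{\omega(q)}\ll QL^{255}$.

For the last claim, let $E$ be the set on which $|\phi|>R^\eta\mathcal N(q)^{1/2}\|\phi\|_2$. It has measure at most $R^{-2\eta}/\mathcal N(q)$. The part of $\phi$ outside $E$ accounts for the second term, since $\cT$ has norm at most $R$ on $L^\infty$. If $\xi$ is supported on $E$, then each of its Fourier coefficients has modulus at most $(\meas E)^{1/2}\|\xi\|_2$. Thus
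\[
\|\cT\xi\|_2^2\le\big(4R^{2-2\eta}+R^2\mathcal N(q)\meas E\big)\|\xi\|_2^2\le5R^{2-2\eta}\|\xi\|_2^2.
\]
The Riesz--Thorin theorem now gives $\|\cT\xi\|_4\ll R^{1-\eta/2}\|\xi\|_4$ for all such $\xi$.
\end{proof}

\begin{lemma}\label{lem:largeD}
There is an absolute constant $C_2$ such that $\int_{\fM'}|f|^4\ll Q/L^2$ if $D>L^{C_2}$.
\end{lemma}

\begin{proof}
Let $C_3\ge200$ be a constant to be chosen. Use \eqref{eq:bilinear} with the least $j$ such that $R_j\ge L^{C_3}$, and split $\cP_j$ into $O(L_2)$ sets $\cP\subset(R,2R]$, with $L^{C_3}\le R\le L^{C_3+1}$. On $\fM'$ we have $|\beta|\le T/X$. By Mellin inversion,
\[
u(y)e(\beta Xy^4)=\int u_\beta(t)y^{it}\dd t,\qquad\text{with}\quad\int|u_\beta|\ll T^2.
\]
It therefore suffices to prove, uniformly in $\cP$ and $t$, that
\begin{equation}\label{eq:goal}
\sum_{q\in\cQ}\sideset{}{^*}\sum_{a\bmod q}\Big|\sum_{p\in\cP}p^{it}G(p^4a/q)\Big|^4\ll\frac{QX}{L^3T^9},
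\end{equation}
where $G(\alpha)=\sum_{v\le V}\varpi_j(v)v^{it}e(\alpha v^4)$ and $V\asymp Y/R$.

For $b=1$ or $b=p^4$, orthogonality, \eqref{eq:fourth} and Lemma~\ref{lem:sieve}(1) give
\begin{equation}\label{eq:crude}
\sum_{q\le Q}\sum_{a\bmod q}|G(ba/q)|^4\ll Q^2V^2+QV^4L^{C_0}\ll QX(D^{-1}+R^{-4}L^{C_0}),
\end{equation}
for an absolute constant $C_0$. The primes $p\mid q$ contribute at most $L_2^6R$ times this amount to \eqref{eq:goal}.

For the other primes, apply Lemma~\ref{lem:mix} with $\phi(a)=G(a/q)$. The first term there contributes $R^{4-2\eta}$ times \eqref{eq:crude}. For the second term, orthogonality gives
\[
\|\phi\|_2^2\ll\frac q{\varphi(q)}\big(V+X^\eps\rho(q)\big),\qquad\rho(q)=\#\{v_1,v_2\le V:v_1\ne v_2,\ q\mid v_1^4-v_2^4\}.
\]
The divisor bound shows that $\sum_q\rho(q)\ll X^\eps V^2$. Moreover, for any pair counted by $\rho(q)$, one of the non-zero integers $v_1\pm v_2$ and $v_1^2+v_2^2$ is divisible by some $d\mid q$ with $d\ge q^{1/3}$. Hence $\rho(q)\ll X^\eps V^2q^{-1/3}\ll V^2X^{-1/9+2\eps}$. The second term thus contributes
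\[
\ll R^5Q\sum_{q\in\cQ}\mathcal N(q)^2\big(V^2+X^\eps\rho(q)^2\big)\ll R^6Q^2V^2+QX^{1+2/49-1/9+\eps}.
\]
In total, the left side of \eqref{eq:goal} is
\[
\ll QX\big(R^{-2\eta}L^{C_0}+R^6D^{-1}+X^{-1/20}\big).
\]
We obtain \eqref{eq:goal} on taking first $C_3$ and then $C_2$ sufficiently large.
\end{proof}

Proposition~\ref{prop:quartic} follows from Lemmas~\ref{lem:smallD} and~\ref{lem:largeD}.

\section{The minor arcs}\label{sec:minor}

We now prove Theorem~\ref{thm:minor}. By bilinearity, we may take two products $w=u_1u_2u_3$ and $w'=u_1'u_2'u_3'$ supported in $\mathcal U$, and show that
\begin{equation}\label{eq:target}
\int_{\fn}\cB\cF=\mu_2^2X\int ww'+O(XK^{-1/4})+o(X).
\end{equation}
Here
\[
\cB(\alpha)=\sum_{x_1,x_2}u_1(x_1/N)u_1'(x_2/N)e\big(c_1\alpha(x_1^2-x_2^2)\big),
\]
and $\cF=f_1g_1\overline{f_2g_2}$, where $f_i,g_i$ are the sums \eqref{eq:fg} formed with the other four factors. Since $|\cF|\le|f_1g_1|^2+|f_2g_2|^2$, Proposition~\ref{prop:mean} holds with $|\cF|$ in place of $|fg|^2$. Put
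\[
a(m)=\int_0^1e(c_1\alpha m)\cF(\alpha)\dd\alpha,\qquad\varrho(m)=\int_0^1e(c_1\alpha m)|f(\alpha)g(\alpha)|^2\dd\alpha,
\]
where $f,g$ are formed with non-negative weights majorising the moduli of those in $f_i,g_i$. Then $|a(m)|\le\varrho(m)=\varrho(-m)$.

Let $U\ge0$ be smooth, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. We first check that a sparse set of divisors makes a small contribution.

\begin{lemma}\label{lem:sparse}
Let $T\ge1$, and let $\mathcal A$ be a set of $O(TNL^{-1/200})$ integers in $[1,TN]$. Then
\[
\sum_{d\in\mathcal A}\sum_{|d'|\le TN}\varrho(dd')\ll T^3XL^{-\theta/200}.
\]
\end{lemma}

\begin{proof}
The sum is at most $\int\cB_0|fg|^2$, where
\[
\cB_0(\alpha)=\sum_{d\in\mathcal A}\sum_{d'\in\ZZ}U\Big(\frac{d'}{TN}\Big)e(c_1\alpha dd')\ll\sum_{d\in\mathcal A}TN(1+TN\|c_1d\alpha\|)^{-3},
\]
by Poisson summation. Thus $\int|\cB_0|\ll\#\mathcal A$ and $\cB_0\ll T^2XL^{-1/200}$. Lemma~\ref{lem:lattice}, with $N$ in place of $T$ and with $C\asymp T$, gives $\cB_0\ll T^3H$. Apply Proposition~\ref{prop:mean} to $T^{-3}\cB_0$, with $D=L^{1/200}$ and $K=L^{1/600}$, and estimate the integral over $\fM(K)$ trivially.
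\end{proof}

The substitution $d=x_1-x_2$, $d'=x_1+x_2$ gives
\[
\cB(\alpha)=\sum_{d\equiv d'\bmod2}W(d/N,d'/N)e(c_1\alpha dd'),\qquad W(s,t)=u_1\Big(\frac{t+s}2\Big)u_1'\Big(\frac{t-s}2\Big).
\]
On the support of $W$ we have $s\ll1$ and $t\asymp1$. Put $D=L^{10^7\kappa}$, and write $W=W_1+W_2$, where $W_1(s,t)=W(s,t)U(Ds)$. Then $W=W^\flat+\Omega$, with
\[
W^\flat(s,t)=W_1(s,t)+W_2(Ds,t/D),\qquad\Omega(s,t)=W_2(s,t)-W_2(Ds,t/D).
\]
Accordingly $\cB=b_0+\cB^\flat+\cB^\Omega$. Here $b_0=N\int u_1u_1'+O(1)$ is the contribution from $d=0$, while $\cB^\flat$ and $\cB^\Omega$ are the contributions from $W^\flat$ and $\Omega$ with $d\ne0$.

We separate the integers with few prime factors in the manner of Hooley \cite{H57}.

\begin{lemma}\label{lem:osc}
If $\kappa$ is sufficiently small, then $\int_0^1\cB^\Omega\cF=o(X)$.
\end{lemma}

\begin{proof}
We treat the terms with $d>0$, the others being handled in the same way. We must bound $\sum_{m\ge1}\varrho(m)|b(m)|$, where
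\[
b(m)=\sum_{\substack{dd'=m\\ d\equiv d'\bmod2}}\Omega(d/N,d'/N).
\]
On the support of $\Omega$ we have $d,d'\ll DN$.

Let $\omega^*(m)=\sum_p\min(2,v_p(m))$, so that $\omega(d)+\omega(d')\le\omega^*(dd')$. If $\omega^*(m)<1.8L_2$, then $d$ or $d'$ has fewer than $0.9L_2$ distinct prime factors. The number of such integers of size $O(DN)$ is
\[
\le0.9^{-0.9L_2}\sum_{d\ll DN}0.9^{\omega(d)}\ll DNL^{-1/200}.
\]
By Lemma~\ref{lem:sparse}, these $m$ contribute $O(D^3XL^{-\theta/200})$.

For the remaining $m$ we have $1\le2^{\omega^*(m)/2}L^{-0.9\log2}$. Put $\phi(u,v)=\Omega(e^u,ve^{-u})$, so that $\Omega(d/N,d'/N)=\phi(\log(d/N),m/X)$. This function is supported where $u\ll\log D$ and $0<v\ll1$, and its derivatives of bounded order are $O(D^{O(1)})$. It is the difference of a function and its translate by $\log D$ in the variable $u$, and hence $\int\phi(u,v)\dd u=0$. Fourier inversion in $v$ gives
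\[
\phi(u,v)=D_2\int\frac{\phi_\xi(u)e(\xi v)}{1+\xi^2}\dd\xi,
\]
where $D_2\ll D^{O(1)}$ and each $\phi_\xi$ satisfies the hypotheses of Lemma~\ref{lem:flat} with $T\ll\log D$.

Fix $\xi$, and let $b_\xi(m)$ be the sum of $\phi_\xi(\log(d/N))$ over $dd'=m$ with $d\equiv d'\bmod2$. If $t$ is odd, squarefree and coprime to $r$, then
\[
b_\xi(rt)=\sum_{\substack{dd'=r\\ d\equiv d'\bmod2}}\Delta_{\phi_\xi}(t;\log(N/d)),\qquad2^{\omega^*(rt)/2}\le\tau(r)2^{\omega(t)/2}.
\]
Define $\Gamma(|c_1|m)=2^{\omega^*(m)/2}|b_\xi(m)|$, with $\Gamma=0$ away from the multiples of $c_1$. Then Lemma~\ref{lem:sieve}(2) applies with $\Gamma_0(t)=2^{\omega(t)/2}\sup_u|\Delta_{\phi_\xi}(t;u)|$. By Lemma~\ref{lem:flat}, the remaining $m$ contribute
\[
\ll D^{O(1)}XL^{-1+31/20-0.9\log2+\eps}\ll D^{O(1)}XL^{-0.07}.
\]
Both contributions are $o(X)$ if $\kappa$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:minor}]
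We consider the three parts of $\cB$ in turn, noting that $\int_{\fN}|\cF|\ll_K1$.

The constant $b_0$ contributes $b_0a(0)+O_K(N)$ to \eqref{eq:target}. Now $a(0)$ is a weighted count of the solutions to $F=0$. If $k=3$, then the divisor bound shows that there are $O(P^{2+\eps})$ solutions with $(y_1,z_1)\ne(y_2,z_2)$. If $k=4$, then $|c_2|y_i^4>|c_3|z_i^4$ for $i=1,2$, by the definition of $\mathcal U$. The four terms of $F$ can therefore cancel in pairs only when $(y_1,z_1)=(y_2,z_2)$, and \eqref{eq:HB} bounds the other solutions by $O(Y^{16/9+\eps})$. In either case, Lemma~\ref{lem:weights}(2) gives
\[
b_0a(0)=\mu_2^2X\int ww'+o(X).
\]

Next, Poisson summation in $d'$ yields
\[
\cB^\flat(\alpha)\ll\sum_{T\in\{N,DN\}}\ \sum_{0<|d|\ll N/D}T(1+T\|2c_1d\alpha\|)^{-3},
\]
with an implied constant independent of $D$. Hence $\int|\cB^\flat|\ll N/D$, and $\cB^\flat\ll H$ by Lemma~\ref{lem:lattice}. Since $Q(\alpha)>K$ on $\fn$, Proposition~\ref{prop:mean} gives
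\[
\int_{\fn}\cB^\flat\cF\ll XK^{-1/4}+XD^{-\theta}.
\]

Finally, let $\alpha=b/M+\gamma/X\in\fN$. Splitting $d$ and $d'$ into classes modulo $2M$, we find that
\[
\cB^\Omega(\alpha)=\lambda_bX\iint\Omega(s,t)e(c_1\gamma st)\dd s\dd t+O_K(D^{O(1)}N),
\]
for some $|\lambda_b|\le1$. The integral vanishes, because $(s,t)\mapsto(Ds,t/D)$ preserves both area and the product $st$. Thus $\int_{\fN}\cB^\Omega\cF=o(X)$, and Lemma~\ref{lem:osc} shows that $\int_{\fn}\cB^\Omega\cF=o(X)$. This establishes \eqref{eq:target}.
\end{proof}

\end{document}
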